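\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry,titlesec,enumitem}
\titleformat{\section}{\normalfont\scshape}{\thesection .}{1em}{}
\setlist{nolistsep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{ThV}{Voisin's Theorem}
\newtheorem*{ThM}{Main Theorem}
\theoremstyle{remark}
\newtheorem{num}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand\cB{\mathscr{B}}
\newcommand\cI{\mathscr{I}}
\newcommand\cJ{\mathscr{J}}
\newcommand\cK{\mathscr{K}}
\newcommand\cL{\mathscr{L}}
\newcommand\cO{\mathscr{O}}
\newcommand\bA{\mathbf{A}}
\newcommand\bC{\mathbf{C}}
\newcommand\bD{\mathbf{D}}
\newcommand\bP{\mathbf{P}}
\newcommand\fS{\mathfrak{S}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
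\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}

\title{Hilbert schemes and syzygies of the secant varieties\\ of an arbitrary K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
Voisin's theorem determines for how many steps the resolution of a K3 surface of Picard rank one is linear. We extend it to all secant varieties, with no restriction on the Picard group. If a complex K3 surface is embedded in $\bP^g$ by a $(2j+p-1)$-very ample line bundle and $g\ge 5j+2p-2$, then the variety swept out by its $j$-secant planes is projectively normal and arithmetically Cohen--Macaulay, and its resolution is linear for $p$ steps. Once the two conditions hold for $p=0$, they are also necessary, the first one provided that the surface contains no smooth rational curve of small degree.
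}

\section{Introduction}

Let $X\subset\bP(V)=\bP^g$ be a complex K3 surface, embedded by a very ample line bundle $L$ with $V=H^0(L)$ and $L\cdot L=2g-2$. For $j\ge1$ let $\Sigma_j$ be the closure of the union of the planes spanned by $j$ points of $X$. Thus $\Sigma_1=X$.

Put $S=\Sym V$. For a graded $S$-module $R$, or a complex of such modules, we write $K_{p,q}(R)=\Tor_p^S(R,\bC)_{p+q}$. We write $K_{p,q}(\Sigma_j)$ when $R$ is the homogeneous coordinate ring of $\Sigma_j$. The variety $\Sigma_j$ has \emph{property $N_{j+1,p}$} if
\[
K_{i,q}(\Sigma_j)=0\qquad\text{for }1\le i\le p,\ q\ne j .
\]
In other words, its ideal is generated in degree $j+1$ and the resolution is linear up to step $p$.

The model for our result is the following.

\begin{ThV}[\cite{V1}]
If $\Pic X$ is generated by $L$ and $g=2k$, then $K_{k-2,2}(X)=0$, that is, $X$ has property $N_{2,k-2}$.
\end{ThV}

Kemeny \cite{Ke} and Rathmann \cite{R} have found short proofs. Rathmann assumes only that all curves in $\vert L\vert$ are integral, and points out that his argument stops short of odd genus. Building on Voisin's work in odd genus \cite{V2}, Aprodu and Farkas \cite{AF} proved Green's conjecture for curves on all K3 surfaces. This settles the question for $j=1$; see also \cite{AKL}.

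For $j\ge2$, Ein, Niu and Park \cite{ENP} have a sharp theorem for curves of large degree. For surfaces, Choi, Lacini, Park and Sheridan \cite{CLPS} prove projective normality and $N_{j+1,p}$ when $L$ is sufficiently positive. Effective bounds for the first secant varieties of adjoint embeddings are given in \cite{CP} and \cite{La}.

We find the exact bounds for K3 surfaces. Recall that $L$ is \emph{$(m-1)$-very ample} if every subscheme of length $m$ imposes independent conditions on $V$.

\begin{ThM}
Let $L$ be a very ample line bundle on a complex \textup{K3} surface $X$, and let $j\ge1$, $p\ge0$. Consider the conditions
\[
\textup{(a$_p$)}\quad L\text{ is $(2j+p-1)$-very ample},\qquad\qquad
\textup{(b$_p$)}\quad g\ge 5j+2p-2 .
\]
\begin{enumerate}
\item[\textup{1.}] If \textup{(a$_p$)} and \textup{(b$_p$)} hold, then $\Sigma_j$ is projectively normal, arithmetically Cohen--Macaulay, and has property $N_{j+1,p}$.
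\item[\textup{2.}] Assume \textup{(a$_0$)} and \textup{(b$_0$)}. If $\Sigma_j$ has property $N_{j+1,p}$, then \textup{(b$_p$)} holds. So does \textup{(a$_p$)}, unless $X$ contains a smooth rational curve of degree at most $2j+p-2$.
\end{enumerate}
\end{ThM}

The Picard rank is arbitrary, and $L$ need not be primitive. We note three special cases.
\begin{enumerate}
\item[(i)] If all curves in $\vert L\vert$ are integral, then (b$_p$) implies (a$_p$), see (\ref{integral}). The case $j=1$, $g=2k$, $p=k-2$ is Voisin's theorem in the form \cite[Theorem 4.5]{R}.
\item[(ii)] Given (b$_p$), and in the absence of rational curves as in part 2, condition (a$_p$) says that the smooth curves in $\vert L\vert$ have Clifford index at least $2j+p-1$ \cite{Kn}. The theorem is then a form of Green's conjecture for secant varieties.
\item[(iii)] If $H$ is ample and $L=\ell H$, then part 1 applies for $\ell\ge 2j+p+1$. This bound is optimal for $p\ge1$, see (\ref{fujita}).
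\end{enumerate}

Following Voisin, we compute Koszul cohomology on Hilbert schemes of points. However, we fix the degree $n$ of the syzygies and let the number $a$ of points vary. The proof of part 1 has three steps.
\begin{enumerate}
\item The syzygies of $\Sigma_j$ measure the difference between certain cohomology groups on $X^{[j-1]}$ and $X^{[j]}$. These groups are weight spaces of a representation of $\mathfrak{sl}_2$. Hence the difference can also be read off at the opposite weights, where $a$ is large.
\item A second family of groups does not depend on $a$ for $a\ge n-1$. This comes from a reciprocity between $X^{[a]}$ and $X^{[n]}$.
\item The two families differ only along the locus of dependent subschemes. We bound its codimension with rank two sheaves, in the manner of Lazarsfeld \cite{L} and of \cite{AF}.
\end{enumerate}
The first two steps rest on Haiman's theorems \cite{H1,H2}. No case of Green's conjecture is used, and the parity of $g$ plays no role.

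Our result has two limitations. We work over $\bC$, whereas \cite{R}, \cite{RS} and \cite{W} treat $j=1$ also in positive characteristic. And for $j\ge2$ we do not know whether rational curves of small degree really obstruct linear syzygies, see (\ref{open}).

\section{Syzygies via the Hilbert scheme}\label{sec2}

This section introduces the two families of cohomology groups and compares them.

\begin{num}
Let $\cI_a$ be the ideal of the universal subscheme in $X^{[a]}\times X$. We write $L^{[a]}$ for the tautological bundle, $L_a$ for the line bundle induced by $L^{\boxtimes a}$, and $\det\cO^{[a]}=\cO(-\delta)$. Put
\[
N=\det L^{[a]}=L_a(-\delta),\qquad
M_a=Rpr_{1,*}(\cI_a\otimes L)\simeq\big[V\otimes\cO\to L^{[a]}\big].
\]
A finite subscheme is \emph{dependent} if it fails to impose independent conditions on $V$. Let $T_a\subset X^{[a]}$ be the locus of dependent subschemes. Outside $T_a$, the complex $M_a$ is a vector bundle of rank $g+1-a$. Exterior and symmetric powers of complexes are derived, so that
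\[
\wedge^bM_a\simeq\big[\wedge^bV\otimes\cO\to\wedge^{b-1}V\otimes L^{[a]}\to\dotsb\to S^bL^{[a]}\big]
\]
in degrees $0,\dots,b$.

We will use the following standard consequence of the depth of regular local rings.
\begin{enumerate}
\item[(D)] Take a bounded complex of vector bundles in degrees $\ge-s$ on a smooth variety, and a closed subset $T$. Then the local cohomology sheaves of the complex along $T$ vanish in degrees less than $\codim T-s$.
\end{enumerate}
\end{num}

\begin{num}\label{facts}
The nested Hilbert scheme $X^{[a,a+1]}$ is smooth, with projections $\pi$ to $X^{[a]}$ and $\rho$ to $X^{[a+1]}$. It is the projectivization $\phi\colon\bP(\cI_a\otimes L)\to X^{[a]}\times X$ \cite{ES}, and the tautological line bundle is $\cL=\Ker(\rho^*L^{[a+1]}\to\pi^*L^{[a]})$. One has
\[
R\phi_*\cO=\cO,\qquad R\phi_*\cL=\cI_a\otimes L,\qquad R\rho_*\cO=\cO^{[a+1]} .
\]
Let $Y_a$ be the isospectral Hilbert scheme, with its maps $\psi$ to $X^{[a]}$ and $\tau$ to $X^a$, and let $P_a=\psi_*\cO$. The invariant and alternating parts of $P_a$ are $\cO$ and $\cO(-\delta)$. We need the following results of Haiman. They are local, hence valid on every smooth surface (compare \cite{Sc}).
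\begin{enumerate}
\item[(H1)] $Y_a$ is Gorenstein and $\psi$ is finite and flat. The functor $\Phi=R\tau_*\psi^*$ is an equivalence from $D^b(X^{[a]})$ to the $\fS_a$-equivariant derived category of $X^a$ \cite{H1,BKR}.
\item[(H2)] $\Phi(\cO)=\cO$, and $R^i\tau_*\psi^*N=0$ for $i>0$. The functor $\Phi\times\mathrm{id}_X$ takes $\cI_a\subset\cO$ to the ideal of $\bigcup_i\{x_i=y\}$ in $X^a\times X$ \cite[Theorem 2.1]{H2}.
\item[(H3)] $R\rho_*\pi^*P_a\cong P_{a+1}$. This is the inductive step in \cite[\S3.8]{H1}.
\end{enumerate}
\end{num}

\begin{num}\label{cech}
For an affine open set $U\subset X$, let $M_a^U$ be the kernel of the surjection $H^0(U,L)\otimes\cO\to L^{[a]}$ on $U^{[a]}$. On $U^{[a,a+1]}$ there is a locally split exact sequence
\[
0\to\rho^*M^U_{a+1}\to\pi^*M^U_a\to\cL\to0 .
\]
Since $\rho^*N=\pi^*N\otimes\cL$, contraction gives a map
\begin{equation}\label{contr}
\pi^*(N\otimes\wedge^bM_a^U)\to\rho^*(N\otimes\wedge^{b-1}M^U_{a+1}).
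\end{equation}
Choose finitely many affine open sets such that any $a+b$ points of $X$ lie in one of them. The sets $U^{[a]}\times U^b$ cover $X^{[a]}\times X^b$ and are affine over $X^{[a]}$. By the K\"unneth formula, the \v Cech complex formed by the sheaves $\wedge^bM_a^U$ is a flat model for $\wedge^bM_a$. Hence (\ref{contr}) induces a map of the same shape for $M_a$ and $M_{a+1}$.
\end{num}

\begin{definition}
Fix $n$ with $0\le n\le g+1$, and put $c=g+1-n$. For $a\ge0$ let
\[
\bA^t(a)=H^t\big(X^{[a]},N\otimes\wedge^{c-a}M_a\big),\qquad
\bD^t(a)=H^t\big(X^{[a]},(\wedge^nM_a)^\vee\big),
\]
where $\bA^t(a)=0$ for $a>c$. We define $f\colon\bA^t(a)\to\bA^t(a+1)$ as the pullback by $\pi$, followed by (\ref{contr}) and by the trace $R\rho_*\cO\to\cO$. We define $f\colon\bD^t(a)\to\bD^t(a+1)$ in the same way, using the dual of $\rho^*\wedge^nM_{a+1}\to\pi^*\wedge^nM_a$.
\end{definition}

Let $\cJ_c\subset L^{\boxtimes c}$ be the sheaf of sections on $X^c$ which vanish on all diagonals.

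\begin{theorem}[Symmetry]\label{sym}
The group $\bA^t(a)$ is the part of $H^t(X^c,\cJ_c)$ which is alternating under $\fS_a\times\fS_{c-a}$. Moreover:
\begin{enumerate}
\item[\textup{1.}] $f^{c-2a}\colon\bA^t(a)\to\bA^t(c-a)$ is bijective for $2a\le c$.
\item[\textup{2.}] $f\colon\bA^t(a-1)\to\bA^t(a)$ is injective for $2a\le c+1$ and surjective for $2a\ge c+1$.
\item[\textup{3.}] For $2a\le c$, the dimension of its cokernel is the multiplicity in $H^t(X^c,\cJ_c)$ of the irreducible representation of $\fS_c$ whose diagram has two columns, of lengths $c-a$ and $a$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first show for affine $U$ that
\begin{equation}\label{local}
H^t(U^{[a]},P_a\otimes N\otimes\wedge^bM_a^U)=0\qquad(t>0).
\end{equation}
For $b=0$ this is (H2). For $b>0$, note that $R\pi_*\cL=M_a^U$ for the projection $\pi\colon U^{[a,a+1]}\to U^{[a]}$. The comultiplication
\[
\wedge^bM_a^U\to M_a^U\otimes\wedge^{b-1}M_a^U=R\pi_*(\cL\otimes\pi^*\wedge^{b-1}M^U_a)
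\]
is split injective. It is adjoint to the contraction, so it factors through $R\pi_*(\cL\otimes\rho^*\wedge^{b-1}M^U_{a+1})$. By (H3), the group in (\ref{local}) is therefore a direct summand of the corresponding group for $(a+1,b-1)$. Induction on $b$ proves (\ref{local}).

Now let $a+b=c$. Since $\cO$ is a summand of $P_a$, the group $\bA^t(a)$ is computed by the \v Cech complex of the spaces $H^0(U^{[a]},N\otimes\wedge^bM_a^U)$. We have $H^0(U^{[a]},N)=\wedge^aH^0(U,L)$, and membership in $\wedge^bM_a^U$ can be tested at reduced subschemes. So these spaces consist of the sections $s(x_1,\dots,x_a;y_1,\dots,y_b)$ of $L^{\boxtimes c}$ over $U^c$ which are alternating in the $x_i$ and in the $y_i$, and vanish for $x_1=y_1$. This proves the first assertion.

On such sections, $f$ is a nonzero multiple of the antisymmetrization in $x_1,\dots,x_a,y_1$. Hence the $\bA^t(a)$ are the weight spaces of the $\mathfrak{sl}_2$-module
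\[
\big(H^t(X^c,\cJ_c)\otimes\mathrm{sgn}\otimes(\bC^2)^{\otimes c}\big)^{\fS_c},
\]
and $f$ is the lowering operator up to nonzero scalars. This gives 1 and 2, and 3 is Schur--Weyl duality.
\end{proof}

The second family is controlled by the next lemma. Let $\cK$ be the radical ideal of the locus of pairs in $X^{[a]}\times X^{[b]}$ which have a point in common. Let $\cI_a^{\boxtimes b}$ be the tensor product of the $b$ pullbacks of $\cI_a$ to $X^{[a]}\times X^b$. It agrees with the derived product, because $\cI_a$ is flat over $X^{[a]}$.

\begin{lemma}\label{kernel}
$(\mathrm{id}\times\Phi)(\cK)\cong\cI_a^{\boxtimes b}$.
\end{lemma}
\begin{proof}
Let $\cK'\to\cO$ correspond to $\cI_a^{\boxtimes b}\to\cO$ under the equivalence, and let $\mathscr C$ be its cone. We show that $\mathscr C=\cO/\cK$ by induction on $a+b$. This is trivial for $ab=0$, and for $a=1$ it is (H2). So let $a\ge2$ and $b\ge1$.

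Let $T$ be the locus where both subschemes are supported at one and the same point. It has dimension $2+(a-1)+(b-1)$, so its codimension is $a+b\ge b+2$. Near a pair outside $T$, all our spaces split analytically according to the points of the support. There $\cK'\to\cO$ is an external product of the same maps for smaller $a+b$. An external product of radical ideals is the radical ideal of the union. So the assertion holds outside $T$.

The inverse of $\Phi$ is its left adjoint $\big(\psi_*(L\tau^*(-)\otimes\omega_\psi)\big)^{\fS_b}$, which preserves bounds on Tor-amplitude by (H1). Since $\cI_a$ has projective dimension one, $\cK'$ is locally a complex of vector bundles in degrees $-b,\dots,0$. By (D), the local cohomology of $\mathscr C$ along $T$ vanishes in degrees $\le0$. Hence $\mathscr C$ is a quotient sheaf of $\cO$ with no sections supported on $T$. The incidence locus has pure codimension two, so $\mathscr C=\cO/\cK$.
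\end{proof}

For $n\ge1$ we consider the following vector bundles on $X^{[n]}$:
\[
Q=\cO^{[n]}/\cO,\qquad \cB_a=N\otimes\wedge^aQ .
\]
As $Q$ has rank $n-1$, we have $\cB_{n-1}=L_n(-2\delta)$ and $\cB_a=0$ for $a\ge n$.

\begin{theorem}[Stabilization]\label{stab}
For $n,a\ge1$ there is a long exact sequence
\[
\dotsb\to H^{a-t}(\cB_a)\to\bD^t(a)^\vee\to\bD^t(a-1)^\vee\to H^{a-t+1}(\cB_a)\to\bD^{t-1}(a)^\vee\to\dotsb
\]
In particular, for $n\ge1$:
\begin{enumerate}
\item[\textup{1.}] $\bD^t(a)=0$ for $t>a\ge0$.
\item[\textup{2.}] If $a\ge n$, then $\dim\bD^t(a)=\dim\bD^t(a-1)$ for all $t$, and $\bD^a(a)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Lemma \ref{kernel} to each of the two factors of $X^{[a]}\times X^{[n]}$. Taking alternating parts for $\fS_n$ and invariants for $\fS_a$, we obtain
\[
R\Gamma(X^{[a]},\wedge^nM_a)\cong R\Gamma(X^{[a]}\times X^{[n]},\cK\otimes pr_2^*N)\cong R\Gamma\big(X^{[n]},N\otimes S^a(Rpr_{1,*}\cI_n)\big).
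\]
Put $W=Rpr_{1,*}\cI_n[2]$. The canonical bundle of $X^{[a]}$ is trivial, so Serre duality gives
\[
\bD^t(a)^\vee\cong H^{-t}(X^{[n]},N\otimes S^aW).
\]
The cohomology sheaves of $W$ are $Q$ in degree $-1$ and $\cO$ in degree $0$. Represent $W$ by a two-term complex of vector bundles. The surjection $W\to\cO$ induces a derivation $S^aW\to S^{a-1}W$. In characteristic zero it is surjective, and its kernel is quasi-isomorphic to $S^a(Q[1])=\wedge^aQ[a]$. This gives the sequence. Assertion 1 follows by induction on $a$, and 2 follows from $\cB_a=0$.
\end{proof}

\begin{proposition}\label{comp}
For $a\le c$ there are maps $\theta\colon\bD^t(a)\to\bA^t(a)$ which commute with $f$ up to sign. They are injective for $n+t<\codim T_a$, and bijective if $T_a$ is empty.
\end{proposition}
\begin{proof}
Let $b=c-a$. The complex $(\wedge^nM_a)^\vee$ lies in degrees $-n,\dots,0$. The map
\[
\wedge^nV^\vee\otimes\cO\cong\wedge^{a+b}V\otimes\cO\to N\otimes\wedge^bV
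\]
defines a morphism of complexes $\theta\colon(\wedge^nM_a)^\vee\to N\otimes\wedge^bM_a$. Its cone is a complex of Eagon--Northcott type. Outside $T_a$, the map $\theta$ is the usual isomorphism for a bundle of rank $n+b$ with determinant $N^{-1}$. By (D), the cone has no cohomology sheaves in degrees below $\codim T_a-n-1$. This gives the assertions on injectivity and bijectivity.

For the compatibility with $f$, we have to compare two morphisms from $\pi^*(\wedge^nM_a)^\vee$ to $\rho^*(N\otimes\wedge^{b-1}M_{a+1})$. The source lies in degrees $\le0$. The target lies in degrees $\ge0$, and its cohomology sheaf in degree $0$ is torsion free. So it suffices to compare them at the generic point, where they agree up to sign by linear algebra.
\end{proof}

\section{Geometry of the dependent subschemes}\label{sec3}

This section bounds the dimension of $T_a$. Lemma \ref{split} and the first part of Proposition \ref{codim} amount to Knutsen's criterion for higher order embeddings \cite{Kn}. We include the arguments because we need their details.

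A \emph{splitting} of $L$ is an expression $L=A+B$ with $A$ effective and nonzero, and $L\cdot A\le L\cdot B$.

\begin{lemma}\label{split}
Given a splitting $L=A+B$, one of the following holds.
\begin{enumerate}
\item[\textup{(i)}] $X$ contains a smooth rational curve of degree at most $A\cdot B-2$.
\item[\textup{(ii)}] $L=A'+B'$, where $A'$ and $B'$ are base point free, $0<A'\cdot B'\le A\cdot B$, and the general $C\in\vert A'\vert$ is smooth and irreducible of positive genus. Every divisor in $\vert B'\otimes\cO_C\vert$ is dependent.
\end{enumerate}
In both cases there is a dependent subscheme of length at most $A\cdot B$.
\end{lemma}
\begin{proof}
If $A^2<0$, then $A$ contains a smooth rational curve, of degree $e\le L\cdot A\le A\cdot B-2$. Any $e+2$ points on it are dependent.

Otherwise $B^2\ge A^2\ge0$, so $h^0(A),h^0(B)\ge2$. Among all expressions $L=A'+B'$ with $h^0(A'),h^0(B')\ge2$, choose one with $A'\cdot B'$ minimal. If $A'\cdot\Delta<0$ for a $(-2)$-curve $\Delta$, then
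\[
(A'-\Delta)\cdot(B'+\Delta)=A'\cdot B'+2A'\cdot\Delta+2-L\cdot\Delta<A'\cdot B' .
\]
So $A'$ is nef, and likewise $B'$. As $L^2>0$, the Hodge index theorem gives $A'\cdot B'>0$.

By \cite{SD}, $A'$ is base point free with smooth irreducible general member, with two exceptions: $A'=k\Gamma$, and $A'=k\Gamma+\Delta$ with $\Gamma\cdot\Delta=1$. Here $\Gamma$ is an elliptic curve and $k\ge2$. Since $L\cdot\Gamma\ge3$, either exception would give $A'\cdot B'\ge2(L\cdot\Gamma-1)>\Gamma\cdot(L-\Gamma)$, against minimality. The same applies to $B'$.

Finally, $\xi\in\vert B'\otimes\cO_C\vert$ is dependent because $L\otimes\cO_C(-\xi)=\omega_C$ and $H^1(C,L)=0$.
\end{proof}

\begin{proposition}\label{codim}\leavevmode
\begin{enumerate}
\item[\textup{1.}] If $2a\le g+1$ and $T_a\ne\emptyset$, then $L$ has a splitting with $A\cdot B\le a$.
\item[\textup{2.}] If $T_m=\emptyset$, then $\codim T_a\ge\min(m+1,\,g+2-a)$ for all $a$.
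\end{enumerate}
\end{proposition}
\begin{proof}
Let $T\subset T_a$ be irreducible and locally closed, with $h^1(L\otimes\cI_Z)=\mu\ge1$ for all $Z\in T$. The nonsplit extensions
\[
0\to\cO_X\xrightarrow{\ s\ }E\to L\otimes\cI_Z\to0\qquad(Z\in T),
\]
taken up to scalars, form a family of dimension $\dim T+\mu-1$. Each is determined by the isomorphism class of the pair $(E,s)$, and this pair has no automorphisms. The sheaf $E$ is torsion free, and $h^0(E)=g+2-a+\mu$. Let $\nu$ be the dimension of the family of these sheaves as a stack, so that $\dim\Aut E$ is subtracted. Then
\begin{equation}\label{count}
\dim T\le\nu+g+3-a .
\end{equation}

If the general $E$ is simple, then $\dim\Ext^1(E,E)=4a-2g-4$. This forces $2a\ge g+2$. Also $\nu\le4a-2g-5$, so (\ref{count}) gives $\codim T\ge g+2-a$.

Otherwise $E$ has an endomorphism of rank one, which we may take to be a projector or of square zero. Hence there is an exact sequence
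\[
0\to B\otimes I'\to E\to A\otimes I\to0,\qquad L\cdot A\le L\cdot B,
\]
where $I,I'$ are ideals of total colength $w=a-A\cdot B$. Either the sequence splits, or $A\otimes I$ embeds into $B\otimes I'$. As $E/s$ is torsion free and $B\neq\cO$, the section $s$ has nonzero image in $A\otimes I$. As $s$ does not split, $A\ne\cO$. So $L=A+B$ is a splitting, which proves 1.

We claim that $\nu\le3w+2A\cdot B-g-3$. The stack of such exact sequences has dimension at most
\[
2w-2-\chi(A\otimes I,B\otimes I')+\dim\Ext^2(A\otimes I,B\otimes I'),
\]
and $\chi(A\otimes I,B\otimes I')=g+1-2A\cdot B-w$. The last term vanishes unless $A=B$ and $I'\subset I$, and then it equals $1$. If $I\ne\cO$, the condition $I'\subset I$ has positive codimension, which compensates for it. If $A=B$ and $I=\cO$, then $E=A\oplus(A\otimes I')$. In that case $\nu\le2w-3$ for $w>0$ and $\nu\le-4$ for $w=0$. This suffices, because $2A\cdot B=g-1$.

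Now (\ref{count}) gives $\codim T\ge A\cdot B$. If $T_m=\emptyset$, then $A\cdot B\ge m+1$ by Lemma \ref{split}.
\end{proof}

\begin{num}\label{integral}
Suppose that all curves in $\vert L\vert$ are integral. Then $T_a=\emptyset$ for $2a\le g+1$. Indeed, take a splitting with $A\cdot B\le a$. If $A^2\ge0$, then $B^2\ge A^2\ge 0$. If $A^2<0$, then $B^2\ge 2g-2a\ge0$. In either case $B$ is effective and nonzero, which is excluded.
\end{num}

\section{The resolution of the secant variety}\label{sec4}

We now prove part 1 of the Main Theorem.

\begin{num}\label{defR}
Assume that $T_j=\emptyset$. For $a\le j$, the total space $\mathbf V_a$ of $(L^{[a]})^\vee$ maps properly onto the affine cone over $\Sigma_a$. Hence
\[
G_a=R\Gamma(\mathbf V_a,\cO)=\bigoplus_{l\ge0}R\Gamma(X^{[a]},S^lL^{[a]})
\]
is a complex of graded $S$-modules with finitely generated cohomology; we put $G_0=\bC$. In degree $n$, its Koszul complex is $R\Gamma(\wedge^nM_a)$. Therefore
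\[
K_{n-q,q}(G_a)=H^q(X^{[a]},\wedge^nM_a)=\bD^{2a-q}(a)^\vee ,
\]
and these groups vanish for $n>g+1$.

Pull back to $X^{[j-1,j]}$, apply $\rho^*L^{[j]}\to\pi^*L^{[j-1]}$, and project $R\pi_*\cO=R\Gamma(\cO_X)\otimes\cO$ onto $\cO[-2]$. This defines an $S$-linear map $G_j\to G_{j-1}[-2]$. We complete it to a triangle
\[
R\to G_j\to G_{j-1}[-2].
\]
The complex $R$ is supported on the cone over $\Sigma_j$, and $H^0(R)=H^0(\mathbf V_j,\cO)$ is a normal domain.

On Koszul cohomology, $G_j\to G_{j-1}[-2]$ is Serre dual to a nonzero multiple of
\[
f_t\colon\bD^t(j-1)\to\bD^t(j),
\]
the map $f$ in degree $t$. To see this, let $\omega$ be the canonical bundle of $X^{[j-1,j]}$. The dual of the projection onto $\cO[-2]$ is multiplication by the unique section of $\omega$, which is the pullback of the volume form of $X^{[j]}$. The resulting map of sheaves $R\rho_*\cO\to R\rho_*\omega\to\cO$ is the ordinary trace where $\rho$ is \'etale, hence everywhere. We conclude that
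\begin{equation}\label{betti}
\dim K_{n-q,q}(R)=\dim\Coker f_{2j-q}+\dim\Ker f_{2j+1-q}.
\end{equation}
By Proposition \ref{comp}, we may replace $\bD^t(a)$ by $\bA^t(a)$ for $a\le j$. (Both groups vanish if $a>c$.) In particular they vanish for $t<0$.
\end{num}

\begin{lemma}\label{length}
Let $T_j=\emptyset$ and $g\ge3j$. Then $K_{i,q}(R)=0$ for $i>g+1-3j$. In degree $n=0$, the only nonzero group is $K_{0,0}(R)=\bC$.
\end{lemma}
\begin{proof}
For $n=0$, the group $\bD^t(a)=H^t(\cO_{X^{[a]}})$ is $\bC$ for $t=0,2,\dots,2a$, and zero otherwise. The maps $f_t$ are injective by Theorem \ref{sym}. This gives the second assertion.

Let $n\ge1$. If $\Coker f_t\ne0$, then $2j\le c$ by Theorem \ref{sym}, and $t\le j$ by Theorem \ref{stab}. The contribution to (\ref{betti}) has
\[
i=n-2j+t\le n-j\le g+1-3j .
\]
If $\Ker f_t\ne0$, then $c-j+1\le j-1$, and $\bD^t(c-j+1)\cong\bA^t(j-1)$ is nonzero. Hence $t\le c-j+1$, and the contribution has $i=n-2j-1+t\le g+1-3j$.
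\end{proof}

The key vanishing is the following. We allow $p=-1$ for use in (\ref{sharp}).

\begin{proposition}\label{low}
Let $p\ge-1$ and $m=2j+p$. Assume that $T_m=\emptyset$, that $g\ge5j+2p-2$, and that $j+p\ge1$. If $K_{i,q}(R)\ne0$ with $i\le p$ and $n=i+q\ge1$, then $q=j$ and $i\ge1$.
\end{proposition}
\begin{proof}
By (\ref{betti}) we have $q\le2j+1$. Hence $n\le m+1$ and $c\ge g-m\ge2j-1$. So all maps $f_t$ are injective, and our group is dual to $\Coker f_t$ for $t=2j-q$. Here
\[
0\le t\le j,\qquad n+t=i+2j\le m,\qquad c\ge2j .
\]
If $t=j$, then $q=j$, and $n>j$ by Theorem \ref{stab}.2. This is the assertion.

Suppose that $t<j$, and put $a=c-j+1$. The bound on $g$ reads $2m\le g+2-j$, so that $a\ge n$. Proposition \ref{codim} gives
\[
\codim T_a\ge\min(m+1,\,n+j)>n+t .
\]
Therefore
\[
\dim\bA^t(j)\le\dim\bD^t(a-1)=\dim\bD^t(a)\le\dim\bA^t(a)=\dim\bA^t(j-1).
\]
The four steps are justified as follows.
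\begin{enumerate}
\item[(i)] The isomorphism $f^{c-2j}$ from $\bA^t(j)=\bD^t(j)$ to $\bA^t(a-1)$ factors through $\bD^t(a-1)$.
\item[(ii)] Theorem \ref{stab} applies, since $a\ge n$.
\item[(iii)] The map $\theta$ is injective by Proposition \ref{comp}.
\item[(iv)] Theorem \ref{sym} applies, since $c-a=j-1$.
\end{enumerate}
Thus the injective map $f_t$ is surjective, a contradiction.
\end{proof}

\begin{proof}[Proof of part \textup{1} of the Main Theorem]
Let $F_\bullet$ be a minimal graded free complex quasi-isomorphic to $R$. By Lemma \ref{length} and Proposition \ref{low}:
\begin{enumerate}
\item[(i)] $F_i=0$ unless $0\le i\le g+1-3j$, and $F_0=S$;
\item[(ii)] $F_i$ is generated in degree $i+j$ for $1\le i\le p$.
\end{enumerate}
The cone over $\Sigma_j$ has dimension at most $3j$. By (D), the complex $F_\bullet$ is therefore a resolution of $H^0(R)$, and this module is cyclic and Cohen--Macaulay. So $S\to H^0(\mathbf V_j,\cO)$ is surjective. Its kernel is the ideal of $\Sigma_j$, and its target is a normal domain.
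\end{proof}

\section{The converse}\label{sec5}

We first show that a dependent subscheme produces a nonlinear syzygy. As in \cite{EGHP}, we restrict the resolution to a suitable linear space.

\begin{proposition}\label{conva}
Let $m=2j+p$ and $2m\le g+1$. Assume \textup{(a$_0$)}, and that $X$ contains no smooth rational curve of degree at most $m-2$. If $\Sigma_j$ has property $N_{j+1,p}$, then $T_m=\emptyset$.
\end{proposition}
\begin{proof}
Suppose not. After lowering $p$, we may assume that $p\ge1$ and that $m$ is the smallest length of a dependent subscheme. By Proposition \ref{codim} and Lemma \ref{split}, we have $L=A'+B'$ as in \ref{split}(ii), with $A'\cdot B'=m$.

Let $C\in\vert A'\vert$ be general, of genus $\gamma\ge1$, and let $\xi\in\vert B'\otimes\cO_C\vert$ be general. Then $\xi$ consists of $m$ distinct points. They span a plane $\Lambda$ of dimension $m-2$, and every proper subset is independent.

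\smallskip
\emph{Step 1: $\Lambda$ contains a plane $\Pi$ of dimension $p-1$ which misses $\Sigma_j$.}
Write $\xi=\zeta+\eta$ with $\deg\zeta=j$. We can choose $\zeta$ so that its class in $\Pic C$ is not locally constant as $\xi$ moves. For otherwise all differences of points of $\xi$ would have constant class. Then so would $mx$ for $x\in\xi$, and $x$ would be a base point.

With this choice, the finite map $\vert\zeta\vert\times\vert\eta\vert\to\vert\xi\vert$ is not surjective. Hence
\[
h^0(\zeta)+h^0(\eta)\le h^0(\xi).
\]
The triples $(C,\zeta,\eta)$ move in dimension $\gamma+h^0(\xi)-1$. Those with a fixed $\eta$ move in dimension at most $h^0(\omega_C(-\eta))+h^0(\zeta)-1$. By Riemann--Roch, the cycles $\eta$ therefore move in a family of dimension at least $m-j+1$.

On the other hand $\dim T_m\le m$, by Proposition \ref{codim} and $T_{m-1}=\emptyset$. So for general $\eta$, the subschemes $Z\in X^{[j]}$ disjoint from $\eta$ with $Z\cup\eta\in T_m$ form a family of dimension at most $j-1$.

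Every point of $\Sigma_j\cap\langle\eta\rangle$ lies in the span of some $Z\in X^{[j]}$. If $Z\cup\eta$ is independent, the point lies in $\langle Z\cap\eta\rangle$. If not, then $Z$ is disjoint from $\eta$, and $\langle Z\rangle\cap\langle\eta\rangle$ is a single point, both by the minimality of $m$. Thus $\dim(\Sigma_j\cap\langle\eta\rangle)\le j-1$. Since $\langle\eta\rangle$ has dimension $j+p-1$, a general $\Pi\subset\langle\eta\rangle$ will do.

\smallskip
\emph{Step 2.} Let $Y\subset\Lambda$ be the union of the planes spanned by $j$ points of $\xi$. Let $F'_\bullet$ be the minimal resolution of its coordinate ring over that of $\Lambda$. We claim that \emph{$F'_p$ is generated in degrees greater than $p+j$.}

Identify the cone over $\Lambda$ with $\bC^m/\bC(1,\dots,1)$, so that the points of $\xi$ are the coordinate vectors. Forms on $\Lambda$ are then the polynomials in $x_1,\dots,x_m$ killed by $\partial=\sum\partial/\partial x_i$. The ideal of $Y$ lies in the ideal $I$ generated by the squarefree monomials of degree $j+1$. In particular $F'_p$ has no generator of degree below $p+j$.

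A generator of degree $p+j$ is a Koszul cycle, which we write as a $(p-1)$-form with coefficients in $I_{j+1}$ that are killed by $\partial$. There are no boundaries in this degree, and the Tor groups of a squarefree monomial ideal lie in squarefree multidegrees. Hence the coefficient of $dx_{i_1}\wedge\dots\wedge dx_{i_{p-1}}$ is a squarefree form of degree $j+1$ in the remaining $2j+1$ variables. But $\partial$ is injective on such forms: it is the raising operator of $\mathfrak{sl}_2$ on the weight $-1$ part of $(\bC^2)^{\otimes(2j+1)}$. This proves the claim.

\smallskip
\emph{Step 3.} Let $F_\bullet$ be the minimal resolution of the coordinate ring of $\Sigma_j$. Let $K_\bullet$ be the Koszul resolution of $\bC$ over the coordinate ring of $\Pi$. Since $Y\subset\Sigma_j$, there are graded maps of complexes $F_\bullet\to F'_\bullet\to K_\bullet$ which send $1$ to $1$. By Step 2 and property $N_{j+1,p}$, the map $F_p\to K_p$ is zero.

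Both $F_\bullet$ and $K_\bullet$ give exact complexes of vector bundles on $\Pi$. The connecting homomorphisms of $K_\bullet$ send $1\in H^0(\cO_\Pi)$ to a generator of
\[
H^{p-1}\big(\Pi,\operatorname{Im}(K_p\to K_{p-1})\big)=H^{p-1}(\Pi,\cO(-p)).
\]
By naturality, this class comes from the sheaf $\operatorname{Im}(F_p\to F_{p-1})$, which maps to zero. This is a contradiction.
\end{proof}

The bound on the genus has a different source, namely the middle cohomology of the line bundle $\cB_{n-1}=L_n(-2\delta)$ on $X^{[n]}$. Let $\mathsf q$ be the Beauville--Bogomolov form, so that $\mathsf q(L_n)=2g-2$ and $\mathsf q(\delta)=2-2n$. The Riemann--Roch formula of \cite{EGL} gives
\begin{equation}\label{rr}
\chi(\cB_{n-1})=\binom{\mathsf q(\cB_{n-1})/2+n+1}{n}=\binom{g+4-3n}{n}.
\end{equation}
We also use Verbitsky's vanishing theorem \cite[\S1.3]{Ve}. It says that if $\mathsf q(\cB,-)$ takes both signs on the K\"ahler cone of $X^{[n]}$, then the line bundle $\cB$ has cohomology only in degree $n$.

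\begin{lemma}\label{middle}
Let $X$ have Picard rank one, and let $g=2n+k-3$ with $2\le k\le n-2$. Assume that $5n\ge2g+4$ and $T_n=\emptyset$. Then $H^0(\cJ_{n+k-2})$ contains the irreducible representation with two columns of lengths $n-2$ and $k$.
\end{lemma}
\begin{proof}
Write $L=\ell H$, where $H$ generates $\Pic X$ and $H^2=2e$. The class
\[
\omega=(e+n)H_n-2e\delta
\]
is nef by the work of Bayer and Macr\`\i\ \cite[Theorem 4.1 and Proposition 10.3]{BM}. Their argument applies for every $n$. Indeed, for $u^2e>1$ the sheaves $H\otimes\cI_Z$ are stable for the stability condition given by $\exp(\sqrt{-1}\,uH)$, because they are torsion free of minimal positive degree. The associated nef class is $(e+n-1+u^2e)H_n-2e\delta$, and $\omega$ is its limit.

Clearly $\mathsf q(\cB_{n-1},H_n)>0$. We claim that
\[
\mathsf q(\cB_{n-1},\omega)=2e\big(\ell(e+n)-4(n-1)\big)<0 .
\]
For $\ell=1$ this follows from $g\le3n-5$. For $\ell\ge2$, Lemma \ref{split} with $A=H$ gives $n\le2(\ell-1)e-1$, while $5n\ge2\ell^2e+6$. Together these imply $2e(5\ell-5-\ell^2)\ge11$, so $\ell\in\{2,3\}$ and $e\ge6$. Then $n>e+2$ for $\ell=2$, and $n>3e+4$ for $\ell=3$, which proves the claim.

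By Verbitsky's theorem, $\cB_{n-1}$ has cohomology only in degree $n$. This group is nonzero by (\ref{rr}), because $g+4-3n<0$. As $M_{n-1}$ is a vector bundle, we have $\bD^{-1}(n-1)=0$, and Theorem \ref{stab} gives
\[
\dim\bD^0(n-2)-\dim\bD^0(n-1)=h^n(\cB_{n-1})>0 .
\]
Here $c=n+k-2$. By Proposition \ref{comp} and Theorem \ref{sym}, the left side equals $\dim\bA^0(k)-\dim\bA^0(k-1)$. This is the multiplicity in question.
\end{proof}

\begin{proof}[Proof of part \textup{2} of the Main Theorem]
It suffices to prove (b$_p$). For then $2(2j+p)\le g+1$, and Proposition \ref{conva} gives the assertion on (a$_p$).

For $j=1$, property $N_{2,p}$ forces a hyperplane section to have Clifford index greater than $p$ \cite[Appendix]{G}. Hence $g\ge2p+3$.

Let $j\ge2$, and suppose that (b$_p$) fails. After lowering $p$, we have $p\ge1$, and $g$ is $5j+2p-3$ or $5j+2p-4$. Condition (a$_0$) is open. By section \ref{sec4}, the Hilbert function of $\Sigma_j$ is
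\[
l\mapsto\chi(S^lL^{[j]})-\chi(S^lL^{[j-1]}),
\]
so it is constant under small deformations of $(X,L)$. Hence the Betti numbers are upper semicontinuous, and we may assume that $X$ has Picard rank one.

Put $m=2j+p$. Let $(n,k)=(m,j)$ in the first case and $(n,k)=(m-1,j+1)$ in the second. Then
\[
g=2n+k-3,\qquad 2n\le g+1,\qquad 5n\ge2g+4 .
\]
As $X$ contains no smooth rational curves, Proposition \ref{conva} shows that $T_n=\emptyset$. Moreover $k\le n-2$, except when $(j,p,g)=(2,1,8)$.

In the exceptional case, $K_{1,2}(\Sigma_2)$ is the only Koszul group of degree $3$. By (\ref{betti}), Theorem \ref{stab} and (\ref{rr}), its dimension is $\chi(X^{[3]},\cB_2)=1$. But a single cubic cannot define $\Sigma_2$, which has codimension three.

In all other cases Lemma \ref{middle} applies. In the second case we also use the inclusion $H^0(\cJ_c)\subset H^0(\cJ_{c-1})\otimes V$. By the branching rule, it allows us to remove a box from the shorter column. In both cases, we find that $H^0(\cJ_{g+1-m})$ contains the representation with columns of lengths $n-2$ and $j$.

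By Theorem \ref{sym}, the map $f_0$ for syzygies of degree $m$ is not surjective. Now (\ref{betti}) gives $K_{p,2j}(\Sigma_j)\ne0$, contrary to $N_{j+1,p}$.
\end{proof}

\begin{remark}\label{sharp}
The bound (b$_0$) is sharp as well. Let $j\ge2$, $g=5j-3$ and $\Pic X=\mathbf ZL$. By (\ref{integral}) we have $T_{2j}=\emptyset$, so $\mathbf V_j$ is birational to the cone over $\Sigma_j$. Lemma \ref{length}, Proposition \ref{low} with $p=-1$, and (D) show that $R=H^0(\mathbf V_j,\cO)$. This is the normalization of the coordinate ring. Lemma \ref{middle} with $(n,k)=(2j,j)$ gives $K_{0,2j}(R)\ne0$. Hence $\Sigma_j$ is not projectively normal.
\end{remark}

\begin{remark}\label{fujita}
Let $L=\ell H$ with $H$ ample and $\ell\ge3$. Then $L$ is very ample \cite{SD}, and $g\ge\ell^2+1$. Every splitting has $A\cdot B\ge\ell$. This is clear if $A^2\le0$. If $A^2>0$, the Hodge index theorem gives $H\cdot A\ge2$ and $A\cdot B\ge L\cdot A/2$. By Proposition \ref{codim}, conditions (a$_p$) and (b$_p$) therefore hold for $\ell\ge2j+p+1$.

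Now suppose that $H\cdot\Gamma=1$ for an elliptic curve $\Gamma$, and let $\ell=2j+p$ with $p\ge1$. Then (a$_p$) fails along $\Gamma$, and $X$ contains no curve of degree less than $\ell$. So $N_{j+1,p}$ fails by part 2 of the Main Theorem.
\end{remark}

\begin{remark}\label{open}
A smooth rational curve of degree $e\le2j+p-2$ violates (a$_p$). For $j=1$, such curves do not obstruct linear syzygies, which depend only on the Clifford index \cite{AF}. One may ask whether, for every $j$, condition (a$_p$) can be replaced by the condition that the Clifford index is at least $2j+p-1$. Our proof does not decide this. The curve produces a locus of codimension $e+2$ in $T_a$, which is too large for Proposition \ref{comp}.
\end{remark}

\end{document}
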